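\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bk}{\breve k}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bH}{\mathbf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sP}{\mathsf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hp}{\hat\psi}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cind}{\operatorname{c-ind}}

\begin{document}

\title[Regular supercuspidals in every residual characteristic]{Regular supercuspidal representations for tame tori in every residual characteristic}
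\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular supercuspidal representations are attached to characters of tamely ramified elliptic tori by means of a Howe factorization, which need not exist when the residual characteristic is small. We attach an irreducible supercuspidal to every tame elliptic regular pair, for any connected reductive group over any non-Archimedean local field. We show that it determines the pair up to conjugacy, and we compute its formal degree. More generally, we classify the irreducible supercuspidals lying over the wild part of such a torus character. The main tool is the Borel-stable Lagrangian of Ivanov and Nie, which takes the place of twisted Levi subgroups and Weil representations.
\end{abstract}

\maketitle

\section{Introduction}

Harish-Chandra parametrized the discrete series of a real reductive group by characters of elliptic maximal tori. For a reductive group $G$ over a non-Archimedean local field $k$ of residual characteristic $p$, the search for an analogue goes back to G\'erardin \cite{Ger} and Howe \cite{Howe}. Kaletha \cite{Kal} obtained one from Yu's construction \cite{Yu}: conjugacy classes of \emph{tame elliptic regular pairs} $(T,\theta)$ parametrize a family of irreducible supercuspidals. Ivanov and Nie \cite{IN} realize this family, for large residue fields, in the cohomology of Deligne--Lusztig type varieties.

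These results exclude $p=2$ and need a Howe factorization of $\theta$. Yu's construction has since been extended to $p=2$ \cite{FS,Tak} and reformulated \cite{FK}, but its input is still a sequence of twisted Levi subgroups. At a bad prime, $\theta$ need not define such a sequence. The sets of roots that it singles out can fail to be Levi subsystems, and can even fail to be closed under addition.

In this article we construct the parametrization for all tame elliptic regular pairs, with no condition on $p$, on the residue field, or on the characteristic of $k$ (Theorem \ref{thm:regular}).

\subsection{The construction and main results}\label{ss:intro}
Let $\mathbb F_q$ be the residue field of $k$, let $\bk$ be the completed maximal unramified extension, and let $F$ be its Frobenius. Representations are smooth, with coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$, where $\ell\neq p$.

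Let $T\subseteq G$ be a maximal torus that splits over a finite tame Galois extension $K/k$, with absolute root system $\Phi$. Let $\psi$ be a character of $T(k)_{0+}$. Put
\[
r_\alpha=\min\{r\ge0;\ \psi\circ\Nm_{K/k}\circ\,\alpha^\vee\text{ is trivial on }K^\times_{r+}\},\qquad \Phi_0=\{\alpha\in\Phi;\ r_\alpha=0\}.
\]
These do not depend on $K$, see \cite[\S2.4]{IN}. We call $(T,\psi)$ a \emph{pair} if
\[
\tag{$*$}\text{no root in $\Phi_0$ is trivial on the maximal $\bk$-split subtorus of $T$.}
\]
Equivalently, inertia preserves a positive system of $\Phi_0$.

Let $\cA(T)$ be the set of Galois-fixed points of the apartment of $T$ in the reduced building over $K$. It is an affine space under the Galois-fixed part $\fa(T)$ of the real span of the coroots. It is a single point exactly when $T$ is elliptic.

For $x\in\cA(T)$, the torus and the root subgroups of depth $r_\alpha/2$ at $x$ give rise to a connected pro-algebraic group $\bJ\subseteq G(\bk)$ and to compact open subgroups
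\[
J^+\subseteq H\subseteq J=\bJ^F,
\]
see \S\ref{sec:prelim}. The character $\psi$ extends canonically to a character $\hp$ of $J^+$. There is a unique irreducible representation $\eta$ of $H$ over $\hp$, and $J/H=\sL^F$ for a connected reductive group $\sL$ over $\mathbb F_q$. We add a subscript $x$ when the point varies.

In \S\ref{sec:kappa} we define \emph{isotropic subgroups} $(I,\chi)$ of $J$. Here $I/J^+$ is an extension of the unipotent radical of a parabolic subgroup of $\sL^F$ by an isotropic subspace of $H/J^+$, and $\chi$ is a character of $I$ extending $\hp$. Our first result supplies a substitute for the Weil representation.

\begin{theorem}\label{thm:kappa}
There is a unique extension $\kappa$ of $\eta$ to $J$ such that $\det\kappa$ has $p$-power order and every isotropic subgroup $(I,\chi)$ acts by $\chi$ on the $\chi|_{I\cap H}$-eigenspace of $\eta$.
\end{theorem}

Our second result describes intertwining. Two characters of subgroups are \emph{compatible} if they agree on the intersection of their domains. Conjugacy of pairs over $\bk$ is explained in \S\ref{ss:conj}.

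\begin{theorem}\label{thm:int}
Let $(T,\psi)$ and $(T',\psi')$ be pairs, and let $x\in\cA(T)$ and $x'\in\cA(T')$. If $\hp_x$ and $\hp'_{x'}$ are compatible, then some pair over $k$ is both $\bJ_x$-conjugate to $(T,\psi)$ and $\bJ'_{x'}$-conjugate to $(T',\psi')$.
\end{theorem}

\subsection{The applications}
A \emph{tame elliptic regular pair} consists of a tame elliptic maximal torus $T$ and a character $\theta$ of $T(k)$ such that $\psi=\theta|_{T(k)_{0+}}$ satisfies $(*)$ and $\theta|_{T(k)_0}$ has trivial stabilizer in $N_G(T)(k)/T(k)$. This is \cite[Definition 3.7.5]{Kal}, except that we take the normalizer in $G$, since a subgroup with root system $\Phi_0$ may not exist.

\begin{theorem}\label{thm:regular}
Let $k$ and $G$ be arbitrary. To each tame elliptic regular pair $(T,\theta)$ there is attached an explicit representation $\sigma_{(T,\theta)}$ of $T(k)J$ with the following properties.
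\begin{enumerate}
\item The representation $\pi_{(T,\theta)}=\cind_{T(k)J}^{G(k)}\sigma_{(T,\theta)}$ is irreducible and supercuspidal.
\item We have $\pi_{(T,\theta)}\cong\pi_{(T',\theta')}$ if and only if $(T,\theta)$ and $(T',\theta')$ are $G(k)$-conjugate.
\end{enumerate}
\end{theorem}

The formal degree is given in Proposition \ref{prop:degree}. The method also reaches representations that are not regular. For an elliptic pair, let $\widehat J$ be the stabilizer of $x$ and $(J^+,\hp)$ in $G(k)$. Call $(\widehat J,\hat\sigma)$ a \emph{cuspidal datum} if $\hat\sigma$ is an irreducible representation of $\widehat J$ with $\hat\sigma|_J\cong\kappa\otimes\rho$, where $\rho$ is a cuspidal, possibly reducible, representation of $\sL^F$.

\begin{theorem}\label{thm:general}
Compact induction gives a bijection from $G(k)$-conjugacy classes of cuspidal data to isomorphism classes of irreducible supercuspidals of $G(k)$ that contain $\hp_x$ for some pair $(T,\psi)$, elliptic or not, and some $x\in\cA(T)$.
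\end{theorem}

\begin{remark}
For odd $p$ that is not bad and does not divide $|\pi_1(G_{\rm der})|$, a parametrization as in Theorem \ref{thm:regular} is due to Kaletha \cite{Kal}. When the sets $\{\alpha;\,r_\alpha\le r\}$ are Levi subsystems, our groups are Yu's, and supercuspidals are induced from them in \cite{Yu,Fin,FS,Tak}.

The closest work without a Howe factorization is that of Liu, Nie and Yu \cite{LNY}. They extend deep level Deligne--Lusztig representations to all primes and obtain a large class of irreducible supercuspidals from elliptic tori. To our knowledge their tori are unramified, as in \cite{Ger}, and we claim no priority in that case. In \S\ref{ss:example} we give a regular supercuspidal of $G_2(\mathbb Q_3)$ that comes neither from an unramified pair nor from one with a Howe factorization. We do not treat wildly ramified tori or Langlands parameters.
\end{remark}

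\subsection{The strategy}
The construction of \cite{IN} rests on the following idea, which is credited there to Xinwen Zhu. For a ramified torus, $\sL$ need not preserve any Lagrangian in the Heisenberg quotient, but a Borel subgroup of $\sL$ does. One can therefore work with the product of its unipotent radical and such a Lagrangian.

This product makes sense without twisted Levi subgroups, and we use it twice. First, induction from it extends $\eta$ to a Sylow pro-$p$ subgroup of $J$, and these extensions glue to $\kappa$. Second, the isotropic subgroups at $x$ are the groups $J^+_y$ at nearby points $y$. This lets us carry an intertwining element to infinity along an apartment, where the Bruhat decomposition applies, and then back.

Several other ingredients are borrowed. For split tori, our groups are variants of Roche's \cite{Roche}, who computed their intertwining under restrictions on $p$. Extending Heisenberg representations through Sylow subgroups is an idea used in \cite{BK,FS}. Moving along an apartment comes from the theory of covers, see \cite{MP,Dat,KY}. Coprime descent of intertwining is as in \cite{Ste}, and the use of cuspidality in Proposition \ref{prop:cusp} follows \cite{MP,Yu,Fin}.

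\subsection{The outline}
The groups are constructed in \S\ref{sec:prelim}. Theorem \ref{thm:kappa} is proved in \S\ref{sec:kappa}, Theorem \ref{thm:int} in \S\ref{sec:int}, and Theorem \ref{thm:general} in \S\ref{sec:sc}. Regular pairs are treated in \S\ref{sec:reg}.

\section{Preliminaries}\label{sec:prelim}

Fix a uniformizer $\varpi$ of $k$, and let $v$ be the valuation with $v(\varpi)=1$. Let $k_m/k$ be unramified of degree $m$. For $K$ as above, put $K_m=Kk_m$ and $E=K\bk$. The group $\operatorname{Gal}(E/\bk)=\langle\tau\rangle$ is cyclic of order $e$ prime to $p$. We always take $m$ divisible by the residue degree of $K/k$, so that $\operatorname{Gal}(K_m/k_m)=\langle\tau\rangle$. We write $N=N_G(T)$.

\subsection{Pro-algebraic groups}
A parahoric subgroup over $\bk$ or $E$ is the limit of its Moy--Prasad quotients, which are perfect algebraic groups over $\overline{\mathbb F}_q$, see \cite[\S2]{IN}. Lang's theorem and the conjugacy of maximal tori pass to such limits. Our local systems come from finite-dimensional quotients. We use two standard facts.

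(A) Let $\tau$ act on a group $P$ that is pro-$p$ or connected pro-unipotent. Then $H^1(\tau,P)=1$. In the first case, a $\tau$-invariant character that is trivial on $P^\tau$ is trivial. In the second case, $P^\tau$ is connected.

(B) An $F$-invariant multiplicative local system on a connected group $P$ has a unique Frobenius structure that is trivial at $1$. Its trace functions are characters of the groups $P^{F^n}$. It is trivial if its character on $P^F$ is trivial. If $P$ is commutative, every character of $P^F$ arises in this way, and the other trace functions are its compositions with the norm maps.

By (A) and Lang's theorem, a surjection with connected pro-unipotent kernel remains surjective on Galois-fixed points. By Chebotarev's theorem, multiplicativity and invariance of rank one local systems can be checked on trace functions.

\subsection{Depths of roots}
Let $(T,\psi)$ be a pair. Since $T(k)_{0+}$ is uniquely $e$-divisible, we can put $\psi_K=\psi\circ\Nm_{K/k}^{1/e}$. Then $\psi_{K_m}$ is the $\tau$-invariant extension of $\psi\circ\Nm_{k_m/k}$. The character $\psi_K\circ\alpha^\vee$ has depth $r_\alpha$. In particular $r_\alpha=r_{-\alpha}\in v(K^\times)$.

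Fix a Chevalley system $(u_\alpha)$ over $K$. For $\beta\ne\pm\alpha$ we have
\[
[u_\alpha(a),u_\beta(b)]=\prod_{i,j>0}u_{i\alpha+j\beta}(C_{ij}a^ib^j).
\]
We choose signs so that, whenever $c=1+ab\neq0$,
\begin{equation}\label{eq:sl2}
u_\alpha(a)u_{-\alpha}(b)u_\alpha(-a)=u_{-\alpha}(b/c)\,\alpha^\vee(c)\,u_\alpha(-a^2b/c).
\end{equation}
The function $\alpha\mapsto r_\alpha/2$ need not be concave, but the structure constants make up for this.

\begin{lemma}\label{lem:depth}
If $\gamma=i\alpha+j\beta$ is a root, with $i,j>0$ and $\beta\neq\pm\alpha$, then
\[
r_\gamma\le\max(r_\alpha,r_\beta)+2v(C_{ij}).
\]
\end{lemma}
\begin{proof}
Put $r=\max(r_\alpha,r_\beta)$. We have
\[
\gamma^\vee=\frac{i|\alpha|^2}{|\gamma|^2}\alpha^\vee+\frac{j|\beta|^2}{|\gamma|^2}\beta^\vee.
\]
If both coefficients are integers, then $r_\gamma\le r$.

Otherwise, inspection of the rank two systems shows that $\alpha,\beta$ are short and $\gamma$ is long, in a system of type $B_2$ or $G_2$. Put $d=2$ or $3$ accordingly. The commutator relations in these types give $C_{ij}=\pm d$, and $d\gamma^\vee=i\alpha^\vee+j\beta^\vee$. Hence $\psi_K\circ\gamma^\vee$ kills the $d$-th powers of $K^\times_{r+}$. If $d=0$ in $k$, there is nothing to prove. If not, these powers contain $K^\times_{(r+2v(d))+}$ by Hensel's lemma.
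\end{proof}

\subsection{Subgroups in the split case}
Let $x$ lie in the apartment of $T$ over $K$, and put
\[
X_\alpha=U_\alpha(K)_{x,r_\alpha/2},\qquad X_\alpha^+=U_\alpha(K)_{x,(r_\alpha/2)+}.
\]
Define
\[
J^+(K)=\langle T(K)_{0+},X^+_\alpha\ (\alpha\in\Phi)\rangle,\qquad H(K)=\langle J^+(K),X_\alpha\ (\alpha\notin\Phi_0)\rangle,
\]
and $J(K)=\langle T(K)_0,X_\alpha\ (\alpha\in\Phi)\rangle$. The same definitions apply over $E$.

\begin{proposition}\label{prop:split}
The following hold. The assertions that do not involve characters also hold over $E$.
\begin{enumerate}
\item For any positive system, $J^+(K)=\prod_{\alpha<0}X^+_\alpha\cdot T(K)_{0+}\cdot\prod_{\alpha>0}X^+_\alpha$, with uniqueness of the factors. The same holds for $H(K)$, with $X_\alpha$ in place of $X^+_\alpha$ for $\alpha\notin\Phi_0$.
\item We have $H(K)=J(K)\cap G(K)_{x,0+}$. The quotient $J(K)/H(K)$ is the group of rational points of a split connected reductive group $\sL_K$. Its roots are the $\alpha\in\Phi_0$ with $X_\alpha\ne X_\alpha^+$, and its Weyl group is represented in $N(K)\cap J(K)$.
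\item The character $\psi_K$ extends to a character $\hp_K$ of $J^+(K)$ that is trivial on all $X_\alpha^+$. The group $J(K)$ normalizes $J^+(K)$ and $\hp_K$.
\item The group $H(K)/J^+(K)=\bigoplus_{\alpha\notin\Phi_0}X_\alpha/X^+_\alpha$ is abelian, and the pairing $\hp_K([\,\cdot\,,\cdot\,])$ on it is nondegenerate.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\beta\ne\pm\alpha$. By Lemma \ref{lem:depth}, the $\gamma$-factor of a commutator of elements of $X_\alpha$ and $X_\beta$ has depth at least $(r_\gamma+\min(r_\alpha,r_\beta))/2$. So it lies in $X_\gamma$. It lies in $X_\gamma^+$ if one of the two elements lies in the corresponding group $X^+$, or if $\alpha,\beta\notin\Phi_0$.

Thus each of our three families of root subgroups is given by a quasi-concave function $f$ in the sense of \cite[6.4.8]{BT}; the rank one condition holds because $f(\alpha)+f(-\alpha)\ge0$. By \cite[6.4.9]{BT}, the group generated by such a family equals $U_f^-U_f^+N_f$. Here $U_f^\pm$ is the product of its positive, resp.\ negative, members, and $N_f$ is generated by the intersections of $N(K)$ with the subgroups generated by two opposite members.

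Such an intersection lies in $\alpha^\vee(K^\times_{f(\alpha)+f(-\alpha)})$, with one exception. If $f(\alpha)=0$ and $X_\alpha\neq X_\alpha^+$, it also contains a lift of the reflection $s_\alpha$. This gives (1).

For (2), let $\sL_K$ be the subgroup of the reductive quotient of $G(K)_{x,0}$ generated by the torus and the stated root groups. By the decomposition above over $E$, its dimension leaves room for no further roots. Its set of roots is symmetric, so it is reductive. If $u^-u^+n\in J(K)$ lies in $G(K)_{x,0+}$, then $u^-$, $u^+$ and $n$ all have trivial image in the reductive quotient, by the Bruhat decomposition. So they lie in $H(K)$.

For (3), the $X_\alpha^+$ generate a normal subgroup of $J^+(K)$. It meets $T(K)$ inside $\prod_\alpha\alpha^\vee(K^\times_{r_\alpha+})$, on which $\psi_K$ is trivial. So $\hp_K$ exists. Commutators of generators of $J(K)$ with generators of $J^+(K)$ lie in $\ker\hp_K$. This follows from the first paragraph, from \eqref{eq:sl2}, and from $[X_\alpha,T(K)_{0+}]\subseteq X_\alpha^+$.

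For (4), the first paragraph and \eqref{eq:sl2} show that the quotient is abelian and that only opposite roots pair nontrivially. For these,
\begin{equation}\label{eq:pairing}
\hp_K([u_\alpha(a),u_{-\alpha}(b)])=\psi_K(\alpha^\vee(1+ab)).
\end{equation}
As $r_\alpha\in v(K^\times)$, the two groups $X_{\pm\alpha}/X_{\pm\alpha}^+$ vanish together. The pairing \eqref{eq:pairing} between them is perfect by the definition of $r_\alpha$.
\end{proof}

By uniqueness in (1), intersections of groups $J_x^+(E)$ or $H_x(E)$ for various $x$ are computed factor by factor. In particular they are connected.

\subsection{Descent to $k$}
Let $x\in\cA(T)$. Put
\[
\bJ^+=J^+(E)^\tau,\qquad \bH=H(E)^\tau,\qquad \bJ=(J(E)^\tau)^\circ,\qquad \sL=(\sL_E^\tau)^\circ.
\]
These groups do not change when $E$ is enlarged. They are connected by (A), and $\sL=\bJ/\bH$ is reductive. Let $J^+,H,J$ be the groups of $F$-fixed points, and let $V=\bH/\bJ^+$. Then $J/H=\sL^F$ and $H/J^+=V^F$.

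Let $\cL_\psi$ be the local system on $T(\bk)_{0+}$ attached to $\psi$ by (B). Pull it back along
\[
J^+(E)\longrightarrow T(E)_{0+}\xrightarrow{\ \Nm^{1/e}\ }T(\bk)_{0+},
\]
where the first map is the projection given by Proposition \ref{prop:split}(1). The trace functions of the pullback are the characters $\hp_{K_m}$. These are independent of the positive system, Galois-invariant and $J(K_m)$-invariant. Hence the restriction $\cL$ of the pullback to $\bJ^+$ is multiplicative, and invariant under $F$ and $\bJ$.

We define $\hp$ to be the character of $J^+$ attached to $\cL$. It extends $\psi$ and is $J$-invariant. Its analogue over $k_m$ is the restriction of $\hp_{K_m}$.

\begin{lemma}\label{lem:heis}
The pairing $\hp([\,\cdot\,,\cdot\,])$ on $V^F$ is nondegenerate. Hence $H$ has a unique irreducible representation $\eta$ over $\hp$, of dimension $q^{\dim V/2}$.
\end{lemma}
\begin{proof}
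An invariant nondegenerate pairing on an abelian $p$-group stays nondegenerate on the $\tau$-fixed part. So the claim holds over $k_m$. Suppose $h\in H$ pairs trivially with $H$. The pullback of $\cL$ along $h'\mapsto[h,h']$ is an $F$-invariant multiplicative local system on $\bH$, and it is trivial by (B). Thus $h$ pairs trivially with $\bH^{F^m}$, and so $h\in J^+$.
\end{proof}

\subsection{Conjugate pairs}\label{ss:conj}
By (B), the numbers $r_\alpha$ can be read off from $\cL_\psi$. So $\bJ^+,\bH,\bJ$ and $\cL$ depend only on $(T_{\bk},\cL_\psi)$ and $x$, compatibly with conjugation by $G(\bk)$. Conjugacy of pairs over $\bk$ always refers to $(T_{\bk},\cL_\psi)$.

Let $\cT=\cT_x$ be the set of $\bJ$-conjugates of $(T_{\bk},\cL_\psi)$. The local system of a member is the restriction of $\cL$, so we denote a member by its torus. A member $T_1\in\cT^F$ is defined over $k$, and gives the pair $(T_1,\hp|_{T_1(k)_{0+}})$. At $x$, this pair has the same groups and the same character $\hp$ as $(T,\psi)$.

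Write $\sS$ and $\sS_1$ for the images of $T(\bk)_0$ and $T_1(\bk)_0$ in $\sL$.

\begin{lemma}\label{lem:tori}
\begin{enumerate}
\item The torus $\sS$ is maximal in $\sL$, and $J\cap T(k)=T(k)_0$.
\item Two members of $\cT$ have the same image in $\sL$ if and only if they are $\bH$-conjugate.
\item Every $F$-stable maximal torus of $\sL$ is the image of a member of $\cT^F$, which is unique up to $H$-conjugacy.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathsf T=T(E)_0/T(E)_{0+}$, so that $\sS=(\mathsf T^\tau)^\circ$. By $(*)$, the centralizer of $\sS$ in $\sL_E$ is $\mathsf T$. Hence the connected group $Z_{\sL}(\sS)$ equals $\sS$, which gives (1).

An element of $N_{\sL}(\sS)$ normalizes $\mathsf T$. Its lifts to $N(E)\cap J(E)$ form a $\tau$-stable coset of $T(E)_{0+}$, which has a fixed point by (A). So $N_{\bJ}(T)$ maps onto $N_{\sL}(\sS)$, which gives (2).

The kernel of this map is $N_{\bH}(T)=T(\bk)_{0+}$. Both it and $\bH$ are connected, so (3) follows from (2) and Lang's theorem.
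\end{proof}

\section{An extension of the Heisenberg representation}\label{sec:kappa}

We fix a pair $(T,\psi)$ and a point $x\in\cA(T)$.

\subsection{Isotropic subgroups}
Let $T_1\in\cT^F$ and $\nu\in\fa(T_1)$. Put $y=x+\epsilon\nu$ with $\epsilon>0$ small, and form the groups of $T_1$ at $y$. Then $J_y^+(E)$ is generated by $J^+(E)$ and the $X_\alpha$ with $\langle\alpha,\nu\rangle>0$. Likewise $J_y(E)$ is generated by $J^+(E)$, $T_1(E)_0$ and the $X_\alpha$ with $\langle\alpha,\nu\rangle\ge0$. Hence
\[
J^+\subseteq J_y^+\subseteq J_y\subseteq J,
\]
and $\hp_y$ extends $\hp$. We call $(I,\chi)=(I_\nu,\chi_\nu)=(J_y^+,\hp_y)$ an \emph{isotropic subgroup} of $J$.

View $\nu$ as an $F$-fixed real cocharacter of $\sS_1$. It defines a parabolic subgroup $\sP_\nu\subseteq\sL$ with unipotent radical $\sU_\nu$. The image of $\bJ_y$ in $\sL$ is $\sP_\nu$, we have $\sL_y=\sP_\nu/\sU_\nu$, and the image of $I$ is $\sU_\nu^F$. By Lemma \ref{lem:tori}(3), every $F$-stable parabolic subgroup occurs in this way.

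The sign of $\langle\alpha,\nu\rangle$ gives an $F$-stable decomposition $V=V_-\oplus V_0\oplus V_+$. The group $B=B_\nu=I\cap H$ is the preimage of $V_+^F$. We claim that
\begin{equation}\label{eq:perp}
B^\perp\text{ is the preimage of }(V_0\oplus V_+)^F,\text{ and it normalizes }(I,\chi).
\end{equation}
Indeed, this preimage lies in $J_y$. So it normalizes $(I,\chi)$ and is contained in $B^\perp$. By Lemma \ref{lem:heis} this forces $\dim V_+\le\dim V_-$. Replacing $\nu$ by $-\nu$ gives equality, and \eqref{eq:perp} follows.

Write $\eta^B$ for the $\chi|_B$-eigenspace of $\eta$. All extensions of $\eta$ will act on the space of $\eta$.

\begin{lemma}\label{lem:local}
The space $\eta^B$ is nonzero. There is a unique extension $\kappa_I$ of $\eta$ to $IH$ in which $I$ acts by $\chi$ on $\eta^B$.
\end{lemma}
\begin{proof}
Choose a subgroup $B\subseteq M\subseteq B^\perp$ with $M/J^+$ Lagrangian, and extend $\chi|_B$ to a character $\mu$ of $M$. By \eqref{eq:perp}, $IM$ is a group and $\chi\mu$ is a character of it. Put
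\[
\kappa_I=\Ind_{IM}^{IH}\chi\mu .
\]
Its restriction to $H$ is $\Ind_M^H\mu=\eta$. The subspace $\eta^B$ is $\Ind_{IM}^{IB^\perp}\chi\mu$, and $I$ acts on it by $\chi$, again by \eqref{eq:perp}. Any other extension is a twist by a character of $I/B$, which gives uniqueness.
\end{proof}

When $\sP_\nu$ is a Borel subgroup, $IM$ is the counterpart of the subgroup that defines the variety in \cite[\S3.3]{IN}.

\begin{lemma}\label{lem:glue}
For isotropic subgroups $(I_1,\chi_1)$ and $(I_2,\chi_2)$, the extensions $\kappa_{I_1}$ and $\kappa_{I_2}$ agree on $I_1H\cap I_2H$.
\end{lemma}
\begin{proof}
Suppose first that $I_1\subseteq I_2$ and $\chi_2|_{I_1}=\chi_1$. Then $I_1$ acts by $\chi_1$ on the nonzero space $\eta^{B_2}\subseteq\eta^{B_1}$ under both extensions. So they agree on $I_1H$.

In general, let $I_i$ come from $T_i$ and $y_i=x+\epsilon\nu_i$. Choose an $F$-stable maximal torus $\sS_3$ of $\sL$ in $\sP_{\nu_1}\cap\sP_{\nu_2}$. Replacing $T_i$ by a $k$-rational $\bJ_{y_i}$-conjugate does not change $(I_i,\chi_i)$. By Lemma \ref{lem:tori}(3) at $y_i$, we may therefore assume $\sS_i\subseteq\sS_3\sU_{\nu_i}$. After conjugating by $I_i$, we may assume $\sS_i=\sS_3$. Now $T_1$ and $T_2$ are $H$-conjugate. Conjugation by $H$ does not change $\kappa_{I_2}$, so we may assume $T_1=T_2$.

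Put $\nu(t)=(1-t)\nu_1+t\nu_2$ for $0\le t\le1$. Then $\sU_{\nu(t)}\supseteq\sU_{\nu_1}\cap\sU_{\nu_2}$, so $\kappa_{I_{\nu(t)}}$ is defined on $I_1H\cap I_2H$. For $t'$ near $t$ we have $I_{\nu(t)}\subseteq I_{\nu(t')}$, with compatible characters. By the first case, the restriction to $I_1H\cap I_2H$ is locally constant in $t$, hence constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kappa}}\label{ss:kappa}
For elliptic $T$ we will need a slightly larger group. Let $A$ be the maximal split central torus of $G$, and put $\Lambda=X_*(A)\otimes\varpi^{\mathbb Z}\subseteq A(k)$. If $T$ is elliptic, then
\begin{equation}\label{eq:primetop}
T(k)/\Lambda T(k)_{0+}\text{ is finite of order prime to }p.
\end{equation}
Indeed, $\bar T=T/A$ is anisotropic and tame, so $\bar T(k)/\bar T(k)_{0+}$ embeds in $\bar T(K)_0/\bar T(K)_{0+}$. Moreover $T(k)_{0+}$ maps onto $\bar T(k)_{0+}$ by \cite[Lemma 3.1.3]{Kal}, and $A(k)/\Lambda A(k)_{0+}$ has order prime to $p$.

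In the elliptic case $T(k)$ fixes $x$, so it preserves $\cT$ and permutes the isotropic subgroups. The following statement contains Theorem \ref{thm:kappa}.

\begin{proposition}\label{prop:kappa}
Let $\widetilde J=\Lambda J$, or let $T$ be elliptic and $\widetilde J=T(k)J$. There is a unique representation $\kappa$ of $\widetilde J/\Lambda$ that extends every $\kappa_I$ and has determinant of $p$-power order.
\end{proposition}
\begin{proof}
The group $\Gamma=\widetilde J/\Lambda H$ is finite. It contains $\sL^F$ with index prime to $p$, by \eqref{eq:primetop}. Choose $I$ whose parabolic subgroup is a Borel subgroup. Then $IH/H$ is a Sylow $p$-subgroup of $\Gamma$.

The representation $\eta$ is $\widetilde J$-invariant, and it extends to $IH$. Its dimension and the order of its determinant are powers of $p$, so it also extends to the preimage of a Sylow subgroup for any other prime \cite[Corollary 8.16]{Isa}. Hence it extends to a representation $\kappa'$ of $\widetilde J/\Lambda$, by \cite[Corollary 11.31]{Isa}.

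Write $\kappa'|_{IH}=\kappa_I\otimes\delta$, with $\delta$ a character of $IH/H$. Since ${}^g\kappa_I\cong\kappa_{{}^gI}$, Lemma \ref{lem:glue} shows that $\delta$ and ${}^g\delta$ are compatible for every $g\in\Gamma$. By the stable element theorem \cite[XII.10.1]{CE}, $\delta$ extends to $\Gamma$. Then $\kappa'\otimes\delta^{-1}$ extends $\kappa_I$ and all its conjugates. For any isotropic subgroup $I'$, the group $I'H$ lies in a conjugate of $IH$. So $\kappa'\otimes\delta^{-1}$ extends $\kappa_{I'}$ as well, by Lemma \ref{lem:glue}.

Extensions with this property differ exactly by the characters of $\Gamma$ of order prime to $p$. As $\dim\eta$ is a power of $p$, exactly one of them has determinant of $p$-power order.
\end{proof}

By uniqueness, $\kappa|_J$ depends only on $x$ and $\cT$.

\subsection{Moving the point}
Let $e_y$ denote the idempotent attached to $(J_y^+,\hp_y)$. A representation of $J$ on which $J^+$ acts by $\hp$ has the form $\kappa\otimes\rho$, with $\rho$ a representation of $\sL^F$. By Theorem \ref{thm:kappa},
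\begin{equation}\label{eq:proj}
e_{x+\epsilon\nu}\text{ acts on }\kappa\otimes\rho\text{ as }e_{B_\nu}\otimes e_{\sU_\nu},
\end{equation}
where $e_{B_\nu}$ projects onto $\eta^{B_\nu}$ and $e_{\sU_\nu}$ projects onto the $\sU_\nu^F$-fixed vectors.

\begin{lemma}\label{lem:cross}
For any representation $W$ of $G(k)$, the operator $e_{x+\epsilon\nu}$ is injective on $e_{x-\epsilon\nu}W$.
\end{lemma}
\begin{proof}
We apply \eqref{eq:proj} to $e_xW$ and treat the two factors separately. By \eqref{eq:perp} we have $B_\nu\cap B_{-\nu}^\perp=J^+$. Hence $e_{B_{-\nu}}e_{B_\nu}e_{B_{-\nu}}=[B_\nu:J^+]^{-1}e_{B_{-\nu}}$. The operator $e_{\sU_\nu}$ is injective on $\sU_{-\nu}^F$-fixed vectors by the theorem of Howlett and Lehrer \cite[Theorem 2.4]{HL}.
\end{proof}

\begin{lemma}\label{lem:move}
Let $\xi$ be a character of an open pro-$p$ subgroup $Q\subseteq G(k)$, compatible with $\hp$. For any isotropic subgroup $(I,\chi)$, some $J$-conjugate of $\chi$ is compatible with $\xi$.
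\end{lemma}
\begin{proof}
The images of $Q\cap J$ and $I$ in $\sL^F$ are $p$-groups. After conjugating $I$, we may assume that they lie in the unipotent radicals of opposite Borel subgroups. Then $Q\cap{}^hI\subseteq B$ for every $h\in H$.

The characters $\xi|_{Q\cap B}$ and $\hp$ have a common extension to $B$, because $B/\ker\hp$ is abelian. By Lemma \ref{lem:heis}, this extension is ${}^h\chi|_B$ for some $h\in H$. Then ${}^h\chi$ is compatible with $\xi$.
\end{proof}

\section{An intertwining theorem}\label{sec:int}

\subsection{Split tori}
In this subsection the base field is $K$, the torus $T$ is split, and $\psi,\psi'$ are characters of $T(K)_{0+}$. Condition $(*)$ is automatic. Note that $\hp_y$ and ${}^g\hp'_{y'}$ are compatible if and only if $e_y\,g\,e'_{y'}\ne0$ in the Hecke algebra of $G(K)$.

\begin{proposition}\label{prop:splitint}
Let $y,y'\in\cA(T)$. If $e_y\,g\,e'_{y'}\neq0$, then $g\in J_y\,n\,J'_{y'}$ for some $n\in N(K)$ with ${}^n\psi'=\psi$.
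\end{proposition}
\begin{proof}
A \emph{wall} for $\psi$ is a hyperplane on which $X_\alpha\ne X_\alpha^+$ for some $\alpha$; the roots $\pm\alpha$ have the same walls. A point on no wall is \emph{generic}. By Lemma \ref{lem:move}, applied on each side, we may assume that $y$ is generic for $\psi$ and $y'$ is generic for $\psi'$.

Let $U^\pm$ be the groups of $K$-points of the unipotent radicals of two opposite Borel subgroups containing $T$. Take a ray from $y$ in a strictly dominant direction that crosses one wall at a time. Let $y=y_0,y_1,\dots$ be points in the successive chambers. If $z$ is the crossing point between $y_i$ and $y_{i+1}$, then for some $\alpha>0$
\begin{equation}\label{eq:wall}
J^+_{y_i}=J_z^+X_{-\alpha},\qquad J^+_{y_{i+1}}=J_z^+X_\alpha,
\end{equation}
where $X_{\pm\alpha}$ are formed at $z$. The groups $J_{y_i}^+\cap U^-$ decrease to $1$, and the groups $J^+_{y_i}\cap U^+$ increase to $U^+$. Choose $y'_0,y_1',\dots$ in the same way. Let $(w_i,w_i')_{i\ge0}$ be the sequence $(y_0,y'_0),(y_1,y'_0),(y_1,y'_1),\dots$, which advances the two points in turn. Put
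\[
\mathcal I_i=\{h\in G(K);\ e_{w_i}\,h\,e'_{w_i'}\ne0\},\qquad \mathcal D_i=\bigcup_{n\in N(K),\ {}^n\psi'=\psi}J^+_{w_i}\,n\,J'^+_{w_i'}.
\]
Both sets are unions of $(J^+_{w_i},J'^+_{w'_i})$-double cosets. We have $g\in\mathcal I_0$, and it suffices to show $g\in\mathcal D_0$.

\emph{Step 1: going to infinity.} Let $g_i\in\mathcal I_i$, and suppose that the next step moves the first point, as in \eqref{eq:wall}. By Lemma \ref{lem:cross} we have $e_{w_{i+1}}e_{w_i}\,g_i\,e'_{w'_i}\ne0$. Hence $g_{i+1}=ug_i\in\mathcal I_{i+1}$ for some $u\in X_{-\alpha}\subseteq J^+_{w_i}\cap U^-$. A step that moves the second point is symmetric.

Starting from $g_0=g$, we obtain a convergent sequence. For every $i$, its limit $g_\infty$ lies in $(J^+_{w_i}\cap U^-)\,g_i\,(J'^+_{w'_i}\cap U^-)$. So we may replace $g$ by $g_\infty$, and assume that $g\in\mathcal I_i$ for all $i$.

Write $g=unu'$ with $u,u'\in U^+$ and $n\in N(K)$. For large $i$ we have $u\in J^+_{w_i}$ and $u'\in J'^+_{w_i'}$, so $n\in\mathcal I_i$. Restricting to $T(K)_{0+}$ gives ${}^n\psi'=\psi$. Thus $g\in\mathcal D_i$ for large $i$.

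\emph{Step 2: coming back.} It remains to show $\mathcal I_i\cap\mathcal D_{i+1}\subseteq\mathcal D_i$. By symmetry, suppose that the step moves the first point, as in \eqref{eq:wall}. It suffices to consider an element $hn\in\mathcal I_i$ with $h\in X_\alpha$ and ${}^n\psi'=\psi$. The point $w=nw'_i$ is generic for $\psi$, and $\hp_{w_i}$ is compatible with ${}^h\hp_w$. Since $N(K)\cap J_z$ fixes $\psi$, it is enough to prove
\[
h\in J^+_{w_i}\,(N(K)\cap J_z)\,J_w^+.
\]
The group $J_w^+$ contains $X_\alpha$ or $X_{-\alpha}$, according to the side of the wall on which $w$ lies. In the first case we are done, so assume $X_{-\alpha}\subseteq J^+_w$.

If $r_\alpha=0$, the claim is the Bruhat decomposition of $J_z/J_z^+$, a finite reductive group with roots $\pm\alpha$. If $r_\alpha>0$, then $huh^{-1}\in J^+_{w_i}\cap{}^hJ_w^+$ for every $u\in X_{-\alpha}$. Compatibility gives $\hp_z([h,u])=1$ for all such $u$. So $h\in X_\alpha^+\subseteq J^+_{w_i}$ by \eqref{eq:pairing}.
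\end{proof}

\subsection{Proof of Theorem \ref{thm:int}}
Choose $K$ splitting both tori. We must show that $\cT_x\cap\cT'_{x'}$ has an $F$-fixed member.

\emph{Step 1: unramified base change.} Consider $\cL\otimes\cL'^{-1}$ on $\bJ^+\cap\bJ'^+$. By hypothesis and (B), it is trivial on the identity component. Being multiplicative, it is geometrically constant on each of the finitely many components. Its Frobenius traces are roots of unity. Hence its trace function over $\mathbb F_{q^m}$ is identically $1$ for sufficiently divisible $m$. Fix such an $m$. The two characters are then compatible over $k_m$.

\emph{Step 2: ramified base change.} We work over $k_m$. By $(*)$, there is a $\tau$-fixed point $y$ near $x$ in the apartment of $T$ that lies on no wall of a root in $\Phi_0$. Choose $y'$ near $x'$ in the same way. Apply Lemma \ref{lem:move} twice. After conjugating $(T,\psi,y)$ by $\bJ^{F^m}$ and $(T',\psi',y')$ by $\bJ'^{F^m}$, we may assume that $\hp_y$ and $\hp'_{y'}$ are compatible over $k_m$.

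They are then compatible over $K_m$. Indeed, their ratio on $J_y^+(K_m)\cap J'^+_{y'}(K_m)$ is $\tau$-invariant and trivial on the $\tau$-fixed points, so it is trivial by (A).

\emph{Step 3: descent to $k_m$.} In this step all groups consist of $K_m$-points. By the choice of $y,y'$, we have $J_y=H_yT_0$ and $J'_{y'}=T'_0H'_{y'}$. The split tori $T$ and $T'$ are conjugate. So Proposition \ref{prop:splitint} gives an element
\[
n\in H_yH'_{y'}\quad\text{with}\quad{}^n(T',\psi'_{K_m})=(T,\psi_{K_m}).
\]
The element $\tau(n)$ has the same properties. Thus $\tau(n)n^{-1}\in N\cap(H_y\cdot{}^nH'_{y'})$.

The groups $H_y$ and ${}^nH'_{y'}$ lie in the pro-$p$ Iwahori subgroups of two alcoves in the apartment of $T$. The double cosets of these two subgroups are indexed by $N/T_{0+}$. Therefore $\tau(n)\in T_{0+}n$, and by (A) we may assume $\tau(n)=n$.

The factorizations $n=h^{-1}h'$ with $h\in H_y$ and $h'\in H'_{y'}$ form a torsor under the pro-$p$ group $H_y\cap H'_{y'}$. By (A), one of them is $\tau$-fixed. Then ${}^h(T,\psi)={}^{h'}(T',\psi')$ over $k_m$, which gives a member $T_1$ of $\cT_x\cap\cT'_{x'}$.

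\emph{Step 4: descent to $k$.} The connected $F$-stable group $\mathbf D=(\bJ\cap\bJ')^\circ$ acts on $\cT_x\cap\cT'_{x'}$. Let $S_1$ be the maximal $\bk$-split subtorus of $T_1$, and let $[S_1]$ be its group of Teichm\"uller points. This is a maximal torus of $\bJ$, hence of $\mathbf D$. By Lang's theorem, after conjugating by $\mathbf D$ we may assume that $[S_1]$ is $F$-stable.

By Lemma \ref{lem:tori}(2), we have $F(T_1)={}^hT_1$ with $h\in\bH$. This $h$ normalizes $[S_1]$. It therefore centralizes $[S_1]$, since $\bH\cap[S_1]=1$.

Let $\mathbf C$ be the centralizer of $[S_1]$ in $\bH$. By Proposition \ref{prop:split}(1), it is the $\tau$-fixed part of the product of $T_1(E)_{0+}$ and the factors of $H(E)$ for roots trivial on $S_1$. So it is connected. These roots vanish on $x'-x$, so $\mathbf C\subseteq\mathbf D$. By Lang's theorem in $\mathbf C$, some $\mathbf C$-conjugate of $T_1$ is $F$-stable. \qed

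\section{Supercuspidal representations}\label{sec:sc}

Let $(T,\psi)$ be an elliptic pair with point $x$. If $g\in\widehat J$, then $\cT$ and ${}^g\cT$ meet by Theorem \ref{thm:int}, and so they coincide. Thus $\widehat J$ is the stabilizer of $(x,\cT)$. It is open and compact modulo the centre, contains $T(k)J$, and normalizes $J$.

\begin{proposition}\label{prop:cusp}
Let $\rho$ be a cuspidal representation of $\sL^F$. Let $(T',\psi')$ be any pair and $x'\in\cA(T')$. If the restriction of $\kappa\otimes\rho$ to $J\cap J'^+_{x'}$ contains $\hp'_{x'}$, then $x'=x$ and $\cT'_{x'}=\cT$.
\end{proposition}
\begin{proof}
The characters $\hp$ and $\hp'_{x'}$ are compatible. Let $T_1$ be given by Theorem \ref{thm:int}, and form all groups with respect to $T_1$. Then $x,x'\in\cA(T_1)$ and $(J'^+_{x'},\hp'_{x'})=(J^+_{x'},\hp_{x'})$. Put $\nu=x'-x$ and $y=x+\epsilon\nu$.

Every root factor of $J_y^+(E)$ lies in $J_x^+(E)$ or in $J^+_{x'}(E)$. Since $J_x^+(E)\cap J_{x'}^+(E)$ is connected, we get
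\[
J_y^+=(J_y^+\cap J_{x'}^+)\,J_x^+.
\]
By construction, $\hp_y$ is compatible with $\hp_x$ and with $\hp_{x'}$. Hence $\kappa\otimes\rho$ contains $\hp_y$. By \eqref{eq:proj}, $\rho$ has a nonzero $\sU_\nu^F$-fixed vector. As $\rho$ is cuspidal, $\nu$ is central in $\sL$.

It follows that $\nu$ is an $F$-fixed real cocharacter of $\sS$. Since $T$ is elliptic, $\nu\in X_*(A)\otimes\mathbb R$. But $\nu$ lies in the span of the coroots, so $\nu=0$. Thus $x'=x$, and both $\cT$ and $\cT'_{x'}$ are the $\bJ$-orbit of $T_1$.
\end{proof}

We use the usual criterion. Let $\sigma$ be an irreducible representation of an open subgroup that contains the centre and is compact modulo it. If only the elements of this subgroup intertwine $\sigma$, then $\cind\sigma$ is irreducible and supercuspidal. Two such induced representations are isomorphic only if the inducing representations intertwine.

\begin{proof}[Proof of Theorem \ref{thm:general}]
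Suppose $g$ intertwines two cuspidal data $(\widehat J',\hat\sigma')$ and $(\widehat J,\hat\sigma)$. By Proposition \ref{prop:cusp}, $g$ carries $(x',\cT')$ to $(x,\cT)$. Hence ${}^g\widehat J'=\widehat J$ and ${}^g\hat\sigma'\cong\hat\sigma$. If the two data are the same, this gives $g\in\widehat J$. So the map is well defined and injective.

Now let $\pi$ be an irreducible supercuspidal containing $\hp_x$ for some pair $(T,\psi)$. By Lemma \ref{lem:tori}(3), we may assume that $\sS$ is elliptic in $\sL$. Write $e_x\pi=\kappa\otimes\rho$. We claim that $T$ is elliptic and $\rho$ is cuspidal. Granting this, an irreducible $\widehat J$-subrepresentation of $e_x\pi$ gives a cuspidal datum, and it induces $\pi$ by Frobenius reciprocity.

Suppose the claim fails. Then there are $T_1\in\cT^F$ and $0\ne\nu\in\fa(T_1)$ such that $\rho$ has a nonzero $\sU_\nu^F$-fixed vector. (If $T$ is not elliptic, take $T_1=T$; then $\sU_\nu=1$.) By \eqref{eq:proj}, there is a nonzero vector $w\in e_{x+\epsilon\nu}\pi$.

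Let $U$ be the unipotent radical of the proper $k$-parabolic subgroup of $G$ defined by $\nu$. Put $U_t=U(k)\cap J^+_{x+t\nu}$. These groups increase to $U(k)$, and $\hp_{x+t\nu}$ is trivial on $U_t$.

The group $J^+_{x+t\nu}$ changes only at a discrete set of values of $t$. At such a value, Proposition \ref{prop:split}(1) and descent give $J^+_{x+(t+\epsilon)\nu}=U_{t+\epsilon}J^+_{x+t\nu}$. So $e_{x+(t+\epsilon)\nu}$ acts on $e_{x+(t-\epsilon)\nu}\pi$ by averaging over $U_{t+\epsilon}$. It is injective there by Lemma \ref{lem:cross}.

By induction, the average of $w$ over every $U_t$ is nonzero. Hence $w$ has nonzero image in the Jacquet module $\pi_U$, a contradiction.
\end{proof}

\section{Regular supercuspidal representations}\label{sec:reg}

\subsection{The representation $\sigma_{(T,\theta)}$}
Let $(T,\theta)$ be a tame elliptic regular pair, and let $\psi=\theta|_{T(k)_{0+}}$. By \eqref{eq:primetop}, $\psi$ has a unique extension $\tilde\psi$ to $T(k)/\Lambda$ of $p$-power order. The character $\theta_0=\theta\tilde\psi^{-1}$ is trivial on $T(k)_{0+}$, so it defines a character of $\sS^F=T(k)_0/T(k)_{0+}$.

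By Lemma \ref{lem:tori}(3), every element of $N_{\sL}(\sS)^F$ lifts to $N_J(T)$, and such a lift fixes $\tilde\psi$. Regularity therefore implies that $\theta_0|_{\sS^F}$ is in general position. The torus $\sS$ is elliptic in $\sL$. By \cite[Theorems 6.8 and 8.3]{DL}, $\rho=\pm R^{\sL}_{\sS}(\theta_0)$ is irreducible and cuspidal for a suitable sign.

We extend $\rho$ to $T(k)J$, in the spirit of \cite[\S3.4.4]{Kal}. Let $\sS_{\rm ad}$ be the image of $\sS$ in the adjoint group of $\sL$. For $t\in T(k)$, the automorphism $\Ad t$ of $\sL$ fixes $\sS$ pointwise, so it lies in $\sS_{\rm ad}^F$. The connected reductive group $\sL\rtimes\sS_{\rm ad}$ has the irreducible Deligne--Lusztig representation
\[
\rho^\sharp=\pm R_{\sS\times\sS_{\rm ad}}^{\sL\rtimes\sS_{\rm ad}}(\theta_0\boxtimes1),
\]
whose restriction to $\sL^F$ is $\rho$. For $s\in\sS^F$, the central element $(s,\Ad s^{-1})$ acts by $\theta_0(s)$. Since $J\cap T(k)=T(k)_0$, the formula
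\[
\tilde\rho(jt)=\theta_0(t)\,\rho^\sharp(jH,\Ad t),\qquad j\in J,\ t\in T(k),
\]
defines a representation of $T(k)J$. With $\kappa$ as in Proposition \ref{prop:kappa}, we set
\[
\sigma_{(T,\theta)}=\kappa\otimes\tilde\rho .
\]
Its restriction to $J$ is irreducible, and the construction commutes with $G(k)$-conjugation. For a character $\delta$ of $T(k)/T(k)_0=T(k)J/J$, we have
\begin{equation}\label{eq:twist}
\sigma_{(T,\theta\delta)}=\sigma_{(T,\theta)}\otimes\delta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Suppose $g$ intertwines $\sigma_{(T',\theta')}$ with $\sigma_{(T,\theta)}$, and put $(T_1,\theta_1)={}^g(T',\theta')$. By Proposition \ref{prop:cusp}, $T_1$ has point $x$, and its pair lies in $\cT^F$. So it defines the same $J$, $\hp$ and $\kappa|_J$ as $T$.

Cancelling $\kappa$ gives $\pm R^{\sL}_{\sS_1}(\theta_{1,0})\cong\rho$. By \cite[Theorem 6.8]{DL}, the two underlying tori with characters are $\sL^F$-conjugate. By Lemma \ref{lem:tori}(3), there is $j\in J$ such that ${}^jT_1=T$ and ${}^j\theta_{1,0}=\theta_0$ on $\sS^F$. On $T(k)_{0+}$, both ${}^j\theta_1$ and $\theta$ are restrictions of $\hp$. Hence
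\[
{}^{jg}(T',\theta')=(T,\theta\delta)\quad\text{with }\delta|_{T(k)_0}=1.
\]

If $(T',\theta')=(T,\theta)$, regularity gives $jg\in T(k)$, so $g\in T(k)J$. This proves (1).

In general, $jg$ also intertwines the two representations. So $\sigma_{(T,\theta)}\otimes\delta\cong\sigma_{(T,\theta)}$ by \eqref{eq:twist}. The restriction to $J$ is irreducible, so $\delta=1$ by Schur's lemma. This proves (2).
\end{proof}

\subsection{The formal degree}
For simplicity assume $A=1$. Let $\mathsf G$ be the reductive quotient of $G(\bk)_{x,0}$, and normalize the Haar measure by $\operatorname{vol}G(k)_{x,0+}=q^{-\dim\mathsf G/2}$. For Kaletha's representations, the following computation is due to Schwein \cite{Sch}.

\begin{proposition}\label{prop:degree}
The formal degree of $\pi_{(T,\theta)}$ is
\[
\frac{q^{(\dim\sS+\sum_{\alpha\in\Phi}r_\alpha)/2}}{[T(k):T(k)_{0+}]}.
\]
\end{proposition}
\begin{proof}
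The formal degree is $\dim\sigma_{(T,\theta)}/\operatorname{vol}(T(k)J)$. We have $\dim\eta=q^{\dim V/2}$ and $\dim\rho=q^{(\dim\sS-\dim\sL)/2}[\sL^F:\sS^F]$. So the degree equals $q^{D+\dim\sS/2}/[T(k):T(k)_{0+}]$, where
\[
D=\log_q[G(k)_{x,0+}:J^+]-\tfrac12\dim V+\tfrac12(\dim\mathsf G-\dim\sL).
\]

For a $\tau$-orbit $C\subseteq\Phi$, let $r_C$ be the common value of $r_\alpha$ on $C$. Let $\Gamma_C$ be the set of Moy--Prasad jumps of $(\bigoplus_{\alpha\in C}\mathfrak g_\alpha(E))^\tau$. This space is a line over the extension of $\bk$ of degree $|C|$. So $\Gamma_C$ is a coset of $|C|^{-1}\mathbb Z$, each jump has multiplicity one, and $\Gamma_{-C}=-\Gamma_C$. Also $r_C\in|C|^{-1}\mathbb Z$, because $\psi_K\circ\alpha^\vee$ is $\tau^{|C|}$-invariant.

Let $\#'$ count the points of a set in an interval, with weight $1/2$ at the endpoints. Taking $\tau$-invariants of the graded pieces in Proposition \ref{prop:split} gives
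\[
D=\sum_{r_C>0}\#'\bigl(\Gamma_C\cap[0,\tfrac{r_C}2]\bigr)
=\tfrac12\sum_{r_C>0}\#'\bigl(\Gamma_C\cap[-\tfrac{r_C}2,\tfrac{r_C}2]\bigr)
=\tfrac12\sum_C|C|\,r_C. \qedhere
\]
\end{proof}

\subsection{An example}\label{ss:example}
Let $k=\mathbb Q_3$ and $K=k(\sqrt{-3})$, and let $G$ be split of type $G_2$. The subgroup $(\mathrm{SL}_2\times\mathrm{SL}_2)/\mu_2$ contains a maximal torus $T$, split by $K$, on which $\operatorname{Gal}(K/k)$ acts by $-1$. It is tame, ramified and elliptic. If $K^1$ is the norm one group, then
\[
T(k)_0=T(k)_{0+}=X_*(T)\otimes K^1_{0+},\qquad K^1_{0+}=\mu_3\times K^1_{3/2},\qquad K^1_{3/2}\cong\mathbb Z_3 .
\]
Let $\chi_1,\chi_2$ be characters of order $3$ of the two factors. They have depths $1/2$ and $3/2$.

The long coroots span a line in $X_*(T)/3$. Choose a basis $\lambda_1,\lambda_2$ of $X^*(T)/3$ such that $\lambda_2$ vanishes on this line. Let $\theta$ be any extension of $\psi=(\chi_1\circ\lambda_1)(\chi_2\circ\lambda_2)$ to $T(k)$. Then $r_\alpha=1/2$ for short roots and $r_\alpha=3/2$ for long roots. So $\Phi_0$ is empty. The Weyl group acts faithfully on $X^*(T)/3$, so $(T,\theta)$ is regular.

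The short roots are not closed under addition, and $\alpha\mapsto r_\alpha/2$ is not concave. Nevertheless, $\pi_{(T,\theta)}$ is an irreducible supercuspidal, of formal degree $3^6/4$. By Theorem \ref{thm:int}, any pair whose character $\hp'_{x'}$ occurs in it is conjugate to $(T,\psi)$ over $\bk$. Such a pair is therefore ramified and has no Howe factorization.

\end{document}
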